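\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\T}{\mathbb T^2}
\newcommand{\na}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\g}{\mathfrak g}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\ls}{\lesssim}
\newcommand{\ol}{\overline}

\title{Partial Regularity for the Two-Dimensional Compressible Navier--Stokes Equations with Large Initial Data and Arbitrary Constant Viscosities}
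\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the barotropic compressible Navier--Stokes equations on the two-dimensional torus, with any adiabatic exponent $\ga>1$ and any admissible constant viscosities. For arbitrary data of finite energy, vacuum included, we construct a global weak solution whose density is locally bounded outside a closed subset of space-time. At every positive time, the slice of this set has upper box dimension at most $4/(\ga+2)$. More precisely, the region where the density exceeds $M$ is covered by $CM^{2+\de}$ discs of radius $M^{-(\ga+2)/2}$. The same estimate holds for all classical solutions and bounds the dimension of their possible blow-up sets. Neither the size of the data nor the bulk viscosity is restricted.
\end{abstract}

\section{Introduction and main results}

This paper is concerned with the barotropic compressible Navier--Stokes system on $\T=\mathbb R^2/\mathbb Z^2$,
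\begin{equation}\label{ns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)-\mu\Delta u-(\mu+\lambda)\na\div u+\na P=0.
\end{cases}
\end{equation}
The unknowns are the density $\rho\ge0$ and the velocity $u$. The pressure and the constant viscosities satisfy
\begin{equation}\label{par}
P=\rho^\ga,\quad \ga>1,\qquad \mu>0,\quad \mu+\lambda\ge0,
\end{equation}
and we write $\nu\triangleq2\mu+\lambda$. We prescribe $(\rho,\rho u)|_{t=0}=(\rho_0,m_0)$ with
\begin{equation}\label{data}
\rho_0\ge0,\qquad \int\rho_0\,dx=1,\qquad
E_0\triangleq\int\Big(\frac{|m_0|^2}{2\rho_0}+\frac{\rho_0^\ga}{\ga-1}\Big)dx<\infty .
\end{equation}

Local classical solutions go back to Nash \cite{N}. Global solutions with bounded density were obtained near equilibrium by Matsumura--Nishida \cite{MN}, and for small energy by Hoff \cite{H}, Huang--Li--Xin \cite{HLX} and Li--Xin \cite{LXin}. For large data, Lions \cite{L} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP,F} constructed global weak solutions, but their theory gives no pointwise bound on the density. Such a bound is the central question, because in two dimensions a classical solution continues as long as its density is bounded \cite{D,SZ}. In three dimensions the density can blow up \cite{MRRS}.

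Two ways of obtaining the bound for large planar flows have been developed, and both strengthen the bulk viscosity. In the first, $\lambda=\rho^\beta$. The condition $\beta>3$ of Vaigant--Kazhikhov \cite{VK} was lowered to $\beta>4/3$ in \cite{HL,FLL}, and recently to $\beta>1$ \cite{FJLL} and $\beta=1$ \cite{FHL,LLY}. In the second, $\lambda$ is a constant that is large in terms of the data. This was done by Danchin--Mucha \cite{DM}, and then by Lei--Xiong on the torus \cite{LX2} and in bounded domains with slip conditions \cite{LX1}. The last paper is our starting point.

We ask what remains of the density bound when the viscosities are fixed and the data are arbitrary. For incompressible flows, the corresponding question is answered by the partial regularity theory of Scheffer \cite{Sc} and Caffarelli--Kohn--Nirenberg \cite{CKN}. We prove a theorem of this kind for \eqref{ns}. To our knowledge, no bound on the spatial dimension of the singular set has been published for this system.

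We use the notation
\[
\int f\,dx=\int_{\T}f\,dx,\quad \dot f=f_t+u\cdot\na f,\quad
Lu=-\mu\Delta u-(\mu+\lambda)\na\div u,\quad G=\nu\div u-P .
\]
The open disc of center $x$ and radius $r$ is $B(x,r)$, and $\|f\|_{p,B}=(|B|^{-1}\int_B|f|^p)^{1/p}$. We write $a\ls b$ for $a\le Cb$. A \emph{particle path} is a solution of $\dot X=u(X,t)$. The upper box dimension is denoted by $\ol{\dim}_B$; it dominates the Hausdorff dimension.

\begin{definition}
A \emph{finite energy weak solution} is a pair $(\rho,u)$, with $\rho\in C([0,\infty);L^1)$ and $u\in L^2_{\rm loc}([0,\infty);H^1)$, that satisfies \eqref{ns} and the initial conditions in the sense of distributions, the continuity equation in the renormalized sense, and, for almost every $t$,
\begin{equation}\label{en}
\int\Big(\frac12\rho|u|^2+\frac P{\ga-1}\Big)(t)\,dx+\int_0^t\!\!\int\big(\mu|\na u|^2+(\mu+\lambda)(\div u)^2\big)dx\,ds\le E_0 .
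\end{equation}
Its \emph{singular set} $S\subset\T\times(0,\infty)$ consists of the points that have no space-time neighborhood on which $\rho$ is essentially bounded. This set is relatively closed. We put $S_t=\{x:(x,t)\in S\}$.
\end{definition}

Our first theorem concerns global weak solutions.

\begin{theorem}\label{th1}
Assume \eqref{par} and \eqref{data}. Then \eqref{ns} has a global finite energy weak solution such that
\begin{equation}\label{dim}
\ol{\dim}_B\,S_t\le\frac4{\ga+2}\qquad\text{for every }t>0 .
\end{equation}
Moreover, let $\de>0$ and $0<T_0<T<\infty$. There is $C=C(\de,T_0,T,\ga,\mu,\lambda,E_0)$ such that, for every $t\in[T_0,T]$ and $M\ge1$,
\begin{equation}\label{cover}
\rho(\cdot,t)\le M\ \text{ a.e.\ outside a union of at most }CM^{2+\de}\text{ discs of radius }M^{-\frac{\ga+2}2}.
\end{equation}
\end{theorem}

The second theorem applies to every classical solution.

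\begin{theorem}\label{th2}
Assume \eqref{par} and \eqref{data}, and let $(\rho,u)$ be a smooth solution with $\rho>0$ on its maximal interval $[0,T^*)$. Then \eqref{cover} holds for all $t\in[T_0,T]$ with $t<T^*$, with $C$ as in Theorem \ref{th1}. If $T^*<\infty$, the blow-up set
\[
\mathcal B=\Big\{x\in\T:\ \limsup_{y\to x,\ t\uparrow T^*}\rho(y,t)=\infty\Big\}
\]
is compact and nonempty, and $\ol{\dim}_B\,\mathcal B\le4/(\ga+2)$.
\end{theorem}

\begin{remark}
The bound $4/(\ga+2)$ is less than $4/3$ for every $\ga>1$. For $\ga>2$ it is less than $1$, so that $S_t$ and $\mathcal B$ are totally disconnected. The discs in \eqref{cover} have total area $CM^{\de-\ga}$, while the energy gives $|\{\rho>M\}|\le CM^{-\ga}$. Up to the factor $M^\de$, a whole neighborhood of $\{\rho>M\}$ therefore obeys the bound that the energy gives for this set itself. The energy alone would allow the set to be dense for every $M$.
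\end{remark}

\begin{remark}
In \cite{DM,LX1,LX2} the density is bounded everywhere, under the assumptions that $\rho_0\in L^\infty$, $u_0\in H^1$ and $\nu$ is large. None of these assumptions is made here. The constants do not depend on any upper or lower bound for $\rho_0$.
\end{remark}

\begin{remark}
Theorem \ref{th1} concerns the solutions that we construct; we do not prove it for every finite energy weak solution. Regularity here means boundedness of the density, and we do not establish higher regularity of $u$ outside $S$. We do not decide whether $S$ can be nonempty or whether the exponent in \eqref{dim} is optimal. Domains with boundary are not treated.
\end{remark}

Let us describe the analysis. Along a particle path,
\begin{equation}\label{ode}
\nu\frac d{dt}\log\rho+P=-G .
\end{equation}
As in \cite{L,D,DM,LX1}, the effective viscous flux $G$ is a material derivative plus a commutator. In \cite{D,DM,LX1} the commutator is bounded through a global estimate of $\sqrt\rho\,\dot u$. Such an estimate is not available near one point if a singularity forms elsewhere: viscous stress crosses vacuum instantly, so the velocity near that point is only known to be square integrable in time. A direct estimate of the commutator by $\|\na u\|_{L^2}^2$ loses a logarithm. Three ingredients overcome this.

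The first is an energy estimate on all dyadic discs around a particle (Proposition \ref{p31}). Each disc is viewed from its own center of mass, and the weights grow at those scales where mass is present. This yields the summability over scales that removes the logarithm. We borrow the use of the fundamental matrix as a weight from Luo--Maz'ya \cite{LM}. The choice of weights is a time-dependent form of hole filling \cite{W}, in the spirit of Wiener's criterion.

The second is an iteration over density levels, in the manner of De Giorgi, around a time where the maximal function of the dissipation is small. It shows that little mass has high density. The damping in \eqref{ode} then turns this into a pointwise bound.

The third prevents high density from entering a disc through its boundary. We let the boundary recede at a speed adapted to the dissipation (Lemma \ref{l46}). Together these give a local criterion, Proposition \ref{p41}. It is stated on cylinders that follow a mollified flow, as in Vasseur \cite{V} and Yang \cite{Y}, and the theorems follow by counting cylinders. The weak solution is a limit of classical solutions whose density is cut down at finitely many times.

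Section 2 contains known facts and a weighted inequality for $L$. Section 3 gives the estimate along a particle path and constructs the approximate solutions. The local criterion is proved in Section 4, and the theorems in Section 5.

\section{Preliminaries}

The following continuation principle is well known. See \cite{N} for local existence and \cite{D,SZ} for the criterion; the higher order estimates on the torus are also given in \cite{LX2}.

\begin{lemma}\label{l21}
Let $\rho_0>0$ and $u_0$ be smooth on $\T$. Then \eqref{ns} has a unique smooth solution with $\rho>0$ on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\rho$ is unbounded on $\T\times[0,T^*)$.
\end{lemma}

We next collect standard inequalities. For $2\le p<\infty$ and $0<r\le1/2$,
\begin{equation}\label{sob}
\|v\|_{p,B(x,r)}^2\ls\log(1/r)\|v\|_{H^1}^2,\qquad
\|v(\cdot+z)-v\|_{L^p(\mathbb R^2)}\ls|z|^{2/p}\|\na v\|_{L^2(\mathbb R^2)} .
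\end{equation}
If $B(x,r)\subset B'$, where $B'$ is a disc of radius at most $1$, and $v_{B'}$ is the mean of $v$ on $B'$, then
\begin{equation}\label{chain}
\|v-v_{B'}\|_{2,B(x,r)}^2\ls\log(1/r)\|\na v\|_{L^2(B')}^2 .
\end{equation}
If $\int\rho\,dx\ge1/2$ and $\|\rho\|_{L^\ga}\ls1$, then $\|v\|_{H^1}^2\ls\int\rho|v|^2dx+\|\na v\|_{L^2}^2$; see \cite{F}. Finally, $\cM\g$ denotes the uncentered maximal function of a finite measure $\g\ge0$ on $\mathbb R$. It satisfies $|\{\cM\g>s\}|\le2\g(\mathbb R)/s$.

Fix a radial nonincreasing $\chi\in C_c^\infty(B(0,2))$ with $\chi=1$ on $B(0,1)$. Put $\zeta=\chi^8$, so that $|\na\zeta|\ls\zeta^{7/8}$. Define
\[
K_r(y)=\zeta(y/r)\frac y{2\pi|y|^2},\qquad \div K_r=\de_0-\eta_r .
\]
Then $\eta_r$ is smooth, is supported in $\{r\le|y|\le2r\}$, has integral one, and satisfies $0\le\eta_r\ls r^{-2}$. Since $\rho\dot u=\na G+\mu\na^\perp\operatorname{curl}u$ and $K_r$ is a gradient,
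\begin{equation}\label{flux}
G-\eta_r*G=K_r*(\rho\dot u),
\end{equation}
where the convolution includes the scalar product.

The fundamental matrix of $L$ is
\[
\Gamma(y)=\frac{\nu+\mu}{4\pi\mu\nu}\log\frac1{|y|}\,I+\frac{\nu-\mu}{4\pi\mu\nu}\,\frac{y\otimes y}{|y|^2}.
\]
For a large constant $\Lambda$, set $\Phi=\zeta(\Gamma+\Lambda I)$ and $\Phi_r=\Phi(\cdot/r)$. Then
\begin{equation}\label{Phi}
\zeta I\le\Phi\ls\zeta\log(4/|y|)\,I,\qquad |\na\Phi|\ls\zeta^{7/8}/|y|,\qquad \Phi_{r/2}\le\Phi_r .
\end{equation}
The next lemma fixes $\Lambda$. Its three-dimensional counterpart \cite{LM} requires a restriction on $\lambda/\mu$; in the plane none is needed.

\begin{lemma}\label{l22}
If $\Lambda=\Lambda(\mu,\lambda)$ is large, every smooth vector field $v$ satisfies
\[
\int Lv\cdot\Phi v\,dy\ge\frac12|v(0)|^2+\int_{|y|<1}|\na v|^2dy-C\int_{1<|y|<2}\big(|v|^2+|\na v|^2\big)dy .
\]
\end{lemma}

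\begin{proof}
Let $\mathcal A$ be the last integral and put $\mathcal S(\na v)=\mu\na v+(\mu+\lambda)(\div v)I$. The left side equals $\int\mathcal S(\na v):\na(\Phi v)$, and the annulus contributes $O(\mathcal A)$. On the unit disc $B$, the integrand is at least
\[
(\mu\Lambda-C)|\na v|^2+\sum_kv_kT_k:\na v,\qquad T_k=\mathcal S(\na(\Gamma e_k)),
\]
with $C$ independent of $\Lambda$. We have $|T_k|\ls1/|y|$, $\div T_k=0$ off the origin, and $\int_{|y|=r}T_k\,y/|y|=-e_k$.

Write $v=\bar v(|y|)+\tilde v$, where $\bar v$ is the circular mean. Wirtinger's inequality gives $\|\tilde v/|y|\|_{L^2(B)}\le\|\na v\|_{L^2(B)}$. Hence replacing $v_k$ by $\bar v_k$ costs $O(\|\na v\|_{L^2(B)}^2)$. Integration by parts and the trace inequality show that
\[
\int_B\bar v_kT_k:\na\tilde v=O\big(\|\na v\|_{L^2(B)}^2+\mathcal A\big).
\]
Finally,
\[
\sum_k\int_B\bar v_kT_k:\na\bar v=-\int_0^1\bar v\cdot\bar v'\,dr=\frac12|v(0)|^2-\frac12|\bar v(1)|^2,\qquad |\bar v(1)|^2\ls\mathcal A .
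\]
Taking $\Lambda$ large completes the proof.
\end{proof}

\section{A Priori Estimates (I): The Density along a Particle Path}

Fix $p_0\in(2,8/3]$ with $4(\mu+\lambda)(p_0-2)\le\mu$, and put $\vt=2-4/p_0\in(0,1/2]$.

Let $X$ be a particle path on $[a,b]$. Let $r_j=2^{-j}r_0$ and $B_j=B(X(t),2r_j)$. Let
\[
a=s_{-1}\le s_0\le s_1\le\cdots,\qquad s_j=b\ \text{ for large }j .
\]
We call $I_j=[s_{j-1},s_j]$ the $j$-th stage and put $r(t)=r_j$ on it. When $s_0=b$ we speak of a single stage. We abbreviate $\zeta_j=\zeta((x-X)/r_j)$ and $\Phi_j=\Phi((x-X)/r_j)$.

\begin{proposition}\label{p31}
There are $\ep_0,C>0$, depending only on $\ga,\mu,\lambda$, with the following property. Suppose that, for every $j$ and $t\in I_j$, the pair $(\rho,u)$ is a classical solution in $B_j$ with $0<\rho\le M$. Suppose that $0<D\le N$ and that, for every $j$,
\begin{equation}\label{h1}
\int_{I_j}\big(\|\na u\|_{L^2(B_j)}^2+M^{2\ga}r_j^2\big)dt\le2^{-\vt j}D,\qquad
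\int_{I_j}\|u\|_{2,B_j}^2dt\le2^{-\vt j}N,
\end{equation}
and, at time $a$,
\begin{equation}\label{h2}
\min_{c\in\mathbb R^2}\int\rho|\Phi_j||u-c|^2dx\le2^{-\vt j}D,\qquad \int\rho|\Phi_0||u|^2dx\le(DN)^{1/2}.
\end{equation}
If $\ep\triangleq M(DN)^{1/2}\le\ep_0$, then $\int_a^b|\dot X|^2dt\le CN$ and, for $a\le t'\le t''\le b$,
\begin{equation}\label{c1}
\nu\log\frac{\rho(X(t''),t'')}{\rho(X(t'),t')}\le\int_{t'}^{t''}\big(\eta_{r(t)}*P-P\big)(X(t),t)\,dt+C\mathcal F+C\ep^{1/2},
\end{equation}
where $\mathcal F=\sum_jr_j^{-1}\int_{I_j}\|\na u\|_{L^2(B_j)}dt$.
\end{proposition}

Only the product $DN$ has to be small, so the velocity itself may be large.

\begin{proof}
Dividing $\rho$ by $M$ and multiplying lengths by $M^{(\ga+1)/2}$ and times by $M^\ga$ preserves \eqref{ns}, and multiplies $D$ and $N$ by $M$. We may therefore assume $M=1$. Then $P\le\rho\le1$ and $D\le\ep\le N$.

\emph{Step 1: one scale.} Let $u_j$ be the mean of $u$ on $B_j$, and put
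\[
o_j=\|\na u\|_{L^2(B_j\setminus B_{j+1})},\quad q_j=\|u-u_j\|_{16,B_j}+o_j,\quad a_j=\|u-\dot X\|_{8,B_j},
\]
\[
\sigma_j=\Big(r_j^{-2}\int\rho\zeta_j\,dx\Big)^{1/4}\ls1,\qquad
e_j=\min_c\int\rho(u-c)\cdot\Phi_j(u-c)\,dx .
\]
Let $c_j$ be the minimizer and $b_j=|\dot X-c_j|$. The Sobolev--Poincar\'e inequality on the annuli gives
\begin{equation}\label{q}
q_j\ls\sum_{i\ge j}2^{-(i-j)/8}o_i .
\end{equation}
Minimality, \eqref{Phi} and H\"older's inequality with exponents $(4/3,8,8)$ give
\begin{equation}\label{e}
e_j+r_j^2\sigma_j^4|c_j-u_j|^2\le\int\rho(u-u_j)\cdot\Phi_j(u-u_j)\,dx\ls r_j^2\sigma_j^3q_j^2 .
\end{equation}
Consequently,
\begin{equation}\label{ab}
\sigma_j|c_j-u_j|^2\ls q_j^2,\qquad \sigma_ja_j^2\ls q_j^2+\sigma_jb_j^2 .
\end{equation}
We have $(\sigma_j^4)'=r_j^{-2}\int\rho(u-\dot X)\cdot\na\zeta_j\,dx$. Further applications of H\"older's inequality yield
\begin{equation}\label{hol}
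|\sigma_j'|\ls\frac{\sigma_j^{1/2}a_j}{r_j},\qquad
r_j^{-2}\int\rho\zeta_j^{3/4}|v|^2|w|^2dx\ls\sigma_j^2\|v\|_{8,B_j}^2\|w\|_{8,B_j}^2 .
\end{equation}

For fixed $c$ and $v=u-c$, the equations imply
\[
\frac12\frac d{dt}\int\rho v\cdot\Phi_jv+\int Lv\cdot\Phi_jv
=\int P\div(\Phi_jv)+\frac12\int\rho v\cdot\big((u-\dot X)\cdot\na\Phi_j\big)v .
\]
Use Lemma \ref{l22} at scale $r_j$, the bound $|\na\Phi_j|\ls\sum_{i\ge j}r_i^{-1}\zeta_i^{7/8}$, the Cauchy--Schwarz inequality and \eqref{hol}. This gives
\begin{equation}\label{one}
\begin{aligned}
&\frac12\frac d{dt}\int\rho v\cdot\Phi_jv\,dx+\frac12|\dot X-c|^2+\sum_{i>j}o_i^2\\
&\quad\ls\|v\|_{2,B_j}^2+o_j^2+r_j\big(\|\na u\|_{L^2(B_j)}+|\dot X-c|\big)+\sum_{i\ge j}r_i\sigma_ia_i\\
&\qquad+\Big(\int\rho\zeta_j|v|^2dx\Big)^{1/2}\sum_{i\ge j}\sigma_i\big(a_i+|\dot X-c|\big)a_i .
\end{aligned}
\end{equation}
Since $c_j$ is a minimizer, \eqref{one} holds with $c=c_j$ and with $e_j'/2$ as its first term.

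\emph{Step 2: summation over scales.} After time $s_j$ we freeze $\sigma_j$ and $e_j$ at their values at $s_j$. For a small constant $\beta>0$, let
\[
W_0=1,\qquad w_j=\beta\sigma_jW_j,\qquad W_{j+1}=W_j+w_j .
\]
We take $\beta$ so small that $W_{j+1}\le2^{\vt/4}W_j$. Telescoping $1/W_j$ gives $\sum_j\sigma_j/W_j\ls1/\beta$. On the stage $I_l$ put
\[
\cE=\sum_{j\ge0}w_je_j,\qquad \cD=\sum_{j\ge l}W_j\big(q_j^2+\sigma_ja_j^2+\sigma_jb_j^2\big).
\]
These series, and the differentiated series below, converge uniformly because the solution is smooth and $\rho>0$. The function $\cE$ is continuous in time.

Multiply \eqref{one}, with $c=c_j$, by $w_j$ and sum over $j\ge l$. On the left,
\[
\sum_{j\ge l}w_j\sum_{i>j}o_i^2=\sum_{i\ge l}W_io_i^2-W_l\|\na u\|_{L^2(B_l)}^2 .
\]
By \eqref{ab}, \eqref{q} and the monotonicity of $W_j$, the first two terms on the right contribute at most
\[
C\beta\sum_{j\ge l}W_jq_j^2\le C\beta\sum_{i\ge l}W_io_i^2,
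\]
with $C$ independent of $\beta$. We fix $\beta$ so that this is absorbed. By \eqref{q} and \eqref{ab}, what remains on the left controls $\cD$. We note also that
\begin{equation}\label{sum}
\sum_{i\ge l}\sigma_ia_i\ls\cD^{1/2}.
\end{equation}

The terms containing a factor $r_j$ or $r_i$ contribute at most $CW_lr_l\cD^{1/2}$. The last line of \eqref{one} contributes at most
\[
C\sum_{i\ge l}\sigma_ia_i^2\sum_{l\le j\le i}w_je_j^{1/2}
+C\Big(\sum_{j\ge l}w_je_j^{1/2}b_j\Big)\sum_{i\ge l}\sigma_ia_i\ls\cE^{1/2}\cD .
\]
Here we used $\sum_{j\le i}w_je_j^{1/2}\le(W_{i+1}\cE)^{1/2}$ and \eqref{sum}. For the derivatives of the weights, \eqref{e} and \eqref{hol} give
\[
|w_j'|e_j\ls\Big(W_j|\sigma_j'|+w_j\sum_{l\le i<j}|\sigma_i'|\Big)e_j^{1/2}r_j\sigma_j^{3/2}q_j
\ls(w_je_j)^{1/2}\,W_j^{1/2}q_j\sum_{l\le i\le j}2^{i-j}\sigma_i^{1/2}a_i .
\]
The sum of this over $j\ge l$ is again at most $C\cE^{1/2}\cD$. Altogether,
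\[
\cE'+c\,\cD\le C\cE^{1/2}\cD+C2^{\vt l/2}\big(\|\na u\|_{L^2(B_l)}^2+r_l^2\big)\quad\text{on }I_l .
\]
By \eqref{h2}, $\cE(a)\ls D$. If $\ep_0$ is small, \eqref{h1} and a continuity argument yield
\begin{equation}\label{ED}
\sup_{[a,b]}\cE+\int_a^b\cD\,dt\ls D .
\end{equation}

\emph{Step 3: kinetic energy and particle velocity.} On $I_l$ put
\[
\alpha(t)=\int\rho\zeta_l|u|^2dx,\qquad U_l=\|u\|_{2,B_l}+\|\na u\|_{L^2(B_l)} .
\]
Testing the momentum equation with $\zeta_lu$ and using \eqref{hol}, we find
\[
\alpha'\ls\big(\|\na u\|_{L^2(B_l)}+r_l+\alpha^{1/2}\sigma_la_l\big)U_l .
\]
Since $\int_{I_l}U_l^2dt\ls2^{-\vt l}N$, the function $\alpha$ increases by at most $C2^{-\vt l/2}\ep$ on $I_l$, as long as $\alpha\le1$. It does not increase when the stage changes. Hence $\alpha\ls\ep$ throughout.

Now take $j=l$ and $c=0$ in \eqref{one}. With \eqref{sum} and Young's inequality,
\[
\frac d{dt}\int\rho u\cdot\Phi_lu\,dx+\frac12|\dot X|^2\ls U_l^2+r_l^2+\cD .
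\]
Because $\Phi_{l+1}\le\Phi_l$, summing over the stages gives $\int_a^b|\dot X|^2dt\ls N$.

\emph{Step 4: the effective viscous flux.} At time $s_l$ define
\[
x_l=\int\rho\zeta_l|u|^2dx,\qquad d_l=\int\rho(\zeta_l-\zeta_{l+1})|u|^2dx,\qquad
\pi_l=r_l^{-2}\int\rho(\zeta_l-\zeta_{l+1})\,dx\le\sigma_l^4 .
\]
Step 3 gives $x_0\ls\ep$ and $x_{l+1}\le x_l-d_l+C2^{-\vt l/2}\ep$. Moreover,
\[
\pi_lr_l^2|c_l|^2\le2d_l+2e_l,\qquad x_l\le2e_l+2\sigma_l^4r_l^2|c_l|^2,
\]
so that $\pi_lx_l\ls d_l+\sigma_le_l$. Let $\widetilde W_0=1$ and $\widetilde W_{l+1}=(1+\beta'\pi_l)\widetilde W_l$. For a small constant $\beta'$ we have $\widetilde W_l\le W_l(b)$ and
\[
\widetilde W_{l+1}x_{l+1}+\tfrac12\widetilde W_ld_l\le\widetilde W_lx_l+C(w_le_l)(b)+C2^{-\vt l/4}\ep .
\]
By \eqref{ED}, $\sum_l\widetilde W_ld_l\ls\ep$. Since $\sum_l\pi_l/\widetilde W_l\ls1$, it follows that
\begin{equation}\label{drop}
\sum_l(\pi_ld_l)^{1/2}\ls\ep^{1/2}.
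\end{equation}

Let $\Psi_l(t)=(K_{r_l}*(\rho u))(X(t),t)$. Then $|\Psi_l-\Psi_{l+1}|\ls(\pi_ld_l)^{1/2}$ at time $s_l$, and $\Psi_l\to0$ as $l\to\infty$. On $I_l$, \eqref{flux} gives
\[
\Psi_l'=(G-\eta_{r_l}*G)(X)+\int\big((\dot X-u)\cdot\na\big)K_{r_l}(X-x)\cdot\rho u\,dx .
\]
By \eqref{hol} and \eqref{sum}, the last integral is at most
\[
C\sum_{i\ge l}\sigma_i(|\dot X|+a_i)a_i\ls|\dot X|\cD^{1/2}+\cD ,
\]
whose time integral is $O(\ep)$. Furthermore,
\[
\sum_l\int_{I_l}\Psi_l'\,dt=\sum_l(\Psi_l-\Psi_{l+1})(s_l)-\Psi_0(a).
\]
The sum on the right is $O(\ep^{1/2})$ by \eqref{drop}. So is $\Psi_0(a)$, by \eqref{drop} with all $s_l$ equal to $a$. The same argument applies with $s_l$ replaced by $\min\{s_l,t\}$. Therefore
\[
\Big|\int_a^t(G-\eta_{r(s)}*G)(X(s),s)\,ds\Big|\ls\ep^{1/2}\qquad\text{for all }t\in[a,b].
\]
Insert this in \eqref{ode} and use $\eta_r*G=\nu\eta_r*\div u-\eta_r*P$. This proves \eqref{c1}.
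\end{proof}

We now construct the approximate solutions. Fix $0<T_0<T$. From here on, constants may also depend on $E_0,T_0,T$. Let $\mathcal T$ be smooth, concave and nondecreasing, with $\mathcal T(s)=s$ for $s\le1$ and $\mathcal T(s)=2$ for $s\ge3$. Put $\mathcal T_H(s)=H\mathcal T(s/H)$.

Take smooth data with energy at most $E_0+1$ and
\begin{equation}\label{dH}
0<\rho_0\le H,\qquad\int\rho_0\,dx=1,\qquad\int\rho_0|u_0|^{p_0}dx\le H .
\end{equation}
Solve \eqref{ns} until $\max\rho$ reaches $4H$. At that time replace $\rho$ by $\mathcal T_H(\rho)\le2H$, keep $u$, and continue in the same way. This is possible by Lemma \ref{l21}. We call the operation a \emph{cut}, and the resulting pair the \emph{$H$-solution}.

A cut does not change $\rho$ where $\rho\le H$. If it removes the density $\rho^\flat\ge0$ and the energy $E^\flat$, then $E^\flat\ge\int\rho^\flat(\frac12|u|^2+H^{\ga-1})\,dx$. Hence
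\begin{equation}\label{cut}
\int\rho^\flat dx\le H^{1-\ga}E^\flat,\qquad\int\rho^\flat|u|\,dx\ls H^{(1-\ga)/2}E^\flat .
\end{equation}
The energy inequality holds, and the sum of all $E^\flat$ is at most $E_0+1$. For large $H$ the mass stays above $1/2$. Thus
\[
g(t)\triangleq1+\|u(t)\|_{H^1}^2
\]
has bounded integral on bounded time intervals. Put $\kappa=(\ga-1)/10$.

\begin{lemma}\label{l32}
For large $H$, the $H$-solution exists on $[0,T+1]$ and has at most $CH^{\ga-\kappa}$ cuts there.
\end{lemma}

\begin{proof}
Test the momentum equation with $|u|^{p_0-2}u$, as in \cite{H}. The choice of $p_0$ gives
\[
\frac d{dt}\int\rho|u|^{p_0}dx\ls\int P^2|u|^{p_0-2}dx\ls H^{2\ga}g .
\]
Cuts decrease this integral, so $\int\rho|u|^{p_0}dx\ls H^{2\ga}$.

Let $Y=H^\kappa$. We claim that two consecutive cut times $a<b$ cannot satisfy both
\begin{equation}\label{both}
b-a\le YH^{-\ga}\qquad\text{and}\qquad\int_a^bg\,dt\le Y^{-6}H^{-1}.
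\end{equation}
The claim bounds the number of cuts by $C(H^\ga/Y+HY^6)\ls H^{\ga-\kappa}$, and Lemma \ref{l21} then gives existence.

Assume \eqref{both}. Starting from $a$, divide $[a,b]$ into intervals whose lengths begin at $H^{-k}$, with $k$ a large constant, double until they reach about $H^{-\ga}$, and then remain constant. In each complete interval choose a time at which $g$ is at most its mean. These times split $[a,b]$ into $O(Y)$ pieces. Each piece has length $O(h)$ for some $h\in[H^{-k},H^{-\ga}]$. For the first piece $h=H^{-k}$, and for the others $hg\ls Y^{-6}H^{-1}$ at the left endpoint.

On each piece apply Proposition \ref{p31} with a single stage and
\[
M=4H,\qquad r_0^2=hH^{-1}Y^{-3},\qquad D=N=CY^{-3}H^{-1}.
\]
The hypotheses follow from \eqref{both} and \eqref{sob}. For \eqref{h2} on the first piece we use instead
\[
\int\rho|\Phi_j||u|^2dx\ls\Big(\int\rho|u|^{p_0}dx\Big)^{2/p_0}(Hr_j^2)^{1-2/p_0}\ls H^{2\ga+1}r_j^\vt
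\]
and take $k$ large. In all cases $\mathcal F+\ep^{1/2}\ls Y^{-3/2}$.

Let $Q$ be the maximum of $\rho$ over the piece, attained at $(X(t''),t'')$, and put $z(t)=\log(Q/\rho(X(t),t))\ge0$. Since $\eta_{r_0}*P-P(X)\le\ga Q^\ga z$, \eqref{c1} gives
\[
\nu z(t)\le\ga Q^\ga\int_t^{t''}z\,ds+CY^{-3/2}.
\]
As $Q^\ga h\ls1$, Gr\"onwall's inequality yields $z\ls Y^{-3/2}$. Thus $\log\max\rho$ grows by at most $CY^{-3/2}$ on each piece, and by at most $CY^{-1/2}$ on $[a,b]$. But it must grow by at least $\log2$. This is a contradiction for large $H$.
\end{proof}

We record the dissipation and the cut times $t_i$ in a single measure on $[0,T+1]$:
\begin{equation}\label{meas}
\g=g\,dt+\sum_i\big(H^{\kappa-\ga}+E_i^\flat\big)\de_{t_i},\qquad \g(\mathbb R)\ls1 .
\end{equation}
An interval whose $\g$-measure is less than $H^{\kappa-\ga}$ contains no cut.

\section{A Priori Estimates (II): Local Upper Bound of the Density}

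In this section $(\rho,u)$ is an $H$-solution and $0<\de<\min\{\kappa,1/10\}$ is fixed. Constants may depend on $\de$, but never on $H$. The level $M$ is always large. All time intervals below are then short and lie inside $(0,T+1)$. Put
\[
h_M=(1+8\nu)M^{-\ga}.
\]
Our aim is the following criterion.

\begin{proposition}\label{p41}
Let $M\ge M_0$, $H\ge H_0(M)$ and $t_*\in[T_0,T]$. Put $R_0=M^{-(\ga+2)/2}$ and $I=[t_*-3h_M,t_*+h_M]$. Let $Z$ solve
\begin{equation}\label{Z}
\dot Z=(\eta_{R_0/2}*u)(Z,t)\quad\text{on }I .
\end{equation}
If
\begin{equation}\label{crit}
\int_I\int_{B(Z(t),R_0)}\big(|\na u|^2+M^\ga P\big)dx\,dt\le M^{-2-5\de},
\end{equation}
then $\rho\le2M$ on $Q_M(Z(t_*),t_*)$, where
\[
Q_M(x,t)\triangleq B(x,R_0/8)\times(t-R_0^3,t+R_0^3).
\]
\end{proposition}

The proof is given at the end of the section. The first two lemmas will be used in two settings.
\begin{itemize}
\item \emph{Local setting.} A radius $R_0$ and a solution $Z$ of \eqref{Z} are fixed. We put $D(t,R)=B(Z(t),R)$, and $f(t)=\|\na u\|_{L^2(D(t,R_0))}^2$ on $I$, extended by zero. We only consider levels for which the length $\ell_M$ defined below is at most $R_0/8$.
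\item \emph{Global setting.} We put $D(t,R)=\T$ for every $R$, and $f(t)=\|\na u\|_{L^2}^2$. Spatial cutoffs are identically one.
\end{itemize}

Given $V\ge1$, define
\[
V_M=\max\{V,M^{\ga-1}\},\qquad \ell_M=V_M^{-1/2}M^{-1-\de},\qquad A_M=M^{2\ga-2\de}\ell_M^2\le M^{\ga-1}.
\]
Note that $A_M$ is nondecreasing in $M$ and that $c\,\ell_M\le\ell_{2M}\le\ell_M/2$. A time $t_1$ is \emph{good at level $M$} if
\begin{equation}\label{good}
\cM\g(t_1)\le V\le M^{\ga+1},\qquad \cM f(t_1)\le A_M,\qquad V\big(1+A_M^{-1/2}\big)\le H^{\kappa/2}.
\end{equation}
It is then good at every higher level. If $32M>H$, the window $|t-t_1|\le h_M$ has $\g$-measure at most $CH^{\kappa/2-\ga}$ and so contains no cut. If $32M\le H$, cuts do not affect the region where $\rho\le16M$. In either case, cuts are no obstacle to using Proposition \ref{p31} in that region and window.

Call $a\in[t_1,t_1+h_M]$ a \emph{starting time} if $g(a)\ls V_M$ and $f(a)\ls A_M$. By \eqref{good}, every subinterval of length $cM^{-\ga}$ contains one. Suppose that $a$ is a starting time, that $r_0$ is a fixed fraction of $\ell_M$, that the discs $B_j$ lie in $D(t,R_0)$ with $\rho\le16M$ there, and that
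\begin{equation}\label{stage}
\int_{I_j}\Big(\frac f{A_M}+\frac g{V_M}+1\Big)dt\ls2^{-j}M^{-\ga}.
\end{equation}
Then \eqref{sob} and Poincar\'e's inequality give \eqref{h1} and \eqref{h2} with
\begin{equation}\label{DN}
D=CM^\ga\ell_M^2,\qquad N=CV_MM^{-\ga}\log M,\qquad \ep\ls M^{-\de}(\log M)^{1/2}.
\end{equation}
Indeed, the two quantities in \eqref{h2} are at most $CMr_j^2A_M$ and $CM\ell_M^2V_M\log M$, respectively. In this situation we also have
\begin{equation}\label{far}
\mathcal F\ls M^{-\de}\sum_j\big(2^jM^\ga|I_j|\big)^{1/2}.
\end{equation}

We first show that little mass has high density. For $\ell\ge\ell_M$ put
\[
m=M^{-\de}\ell^2,\qquad h=h_M\ell/\ell_M .
\]
We say that $\cP(M,\ell,R)$ holds if
\begin{equation}\label{P}
\sup_{|t-t_1|\le h}\int_{D(t,R)}(\rho-M)_+dx\le Mm,\qquad
\int_{t_1-h}^{t_1+h}\!\!\int_{D(t,R)\cap\{\rho>M\}}P\,dx\,dt\le M^\ga mh .
\end{equation}

\begin{lemma}\label{l42}
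Let $t_1$ be good at level $M$ and let $\ell_M\le\ell\le1/4$. In the local setting assume $2\ell\le R\le R_0$. Assume that $\ell=\ell_M$ or $2M\le H$. Then $\cP(M,\ell,R)$ implies $\cP(2M,\ell',R-\ell)$, where
\[
\ell'=\ell_{2M}\max\{1,M^{-\de/20}\ell/\ell_M\}.
\]
\end{lemma}

\begin{proof}
Write $\ls_*$ for an inequality that holds up to a factor $CM^{\de/10}$. Since $m\ge M^{-C}$, sufficiently small powers of $m$ can be absorbed in this factor. On $D(t,R)$ we have $\rho\le M+(\rho-M)_+$, and the last function is bounded by $Mm$ in $L^1$ and by $C$ in $L^\ga$. Interpolate these bounds and use Sobolev's inequality. For fixed $q>1$ close to $1$, fixed large $p$, and every $U\ge0$ supported in $D(t,R)$, we obtain
\begin{equation}\label{split}
\int\rho|u|U\,dx\ls_*Mg^{1/2}\big(\|U\|_{L^q}+m\|U\|_{L^p}\big).
\end{equation}
In the local setting, every $L^p(D(t,R_0))$ norm of $u-\dot Z$ with $p<\infty$ is at most $C_pf^{1/2}$.

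Let $\varphi$ be a cutoff moving with $Z$. We take it equal to $1$ on $D(t,R-\ell)$, supported in $D(t,R-\ell/2)$, and with $|\na\varphi|\ls1/\ell$. Let $F=\varphi\,b(\rho/M)$, where $b$ is smooth and nondecreasing, $b=0$ on $[0,3/2]$ and $b=1$ on $[2,\infty)$. Cuts do not change $F$. We have
\[
F_t+\div(Fu)=\Sigma\triangleq\varphi\big(b-(\rho/M)b'\big)\div u+b\,(u-\dot Z)\cdot\na\varphi .
\]
Both $F$ and $\Sigma$ vanish outside a set of measure $2m$. Since $m^{1/2}/\ell=M^{-\de/2}$, we have $\|\Sigma\|_{L^2}\ls f^{1/2}$.

Let $K=K_{\ell/4}$, $\eta=\eta_{\ell/4}$ and $\psi=K*(\rho u)$. Between cuts, \eqref{flux} gives
\begin{equation}\label{id}
\begin{aligned}
\int F(P-\eta*P)={}&\nu\int F(\div u-\eta*\div u)-\frac d{dt}\int F\psi+\int\Sigma\psi\\
&+\iint F(x)\big((u(x)-u(y))\cdot\na\big)K(x-y)\cdot\rho u(y)\,dy\,dx .
\end{aligned}
\end{equation}
The first term on the right is at most $C(mf)^{1/2}$. To treat the others, put
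\[
U_1=|K|*F,\qquad U_2=|K|*|\Sigma|,\qquad
U_3(y)=\int_{|z|<\ell/2}F(y+z)\frac{|u(y+z)-u(y)|}{|z|^2}\,dz .
\]
We use Young's inequality for $U_1$ and $U_2$. For $U_3$ we use Minkowski's inequality and \eqref{sob}, after extending $u$ from $D(t,R_0)$. The result is
\[
\|U_1\|_{L^q}\ls_*\ell m,\quad\|U_1\|_{L^\infty}\ls m^{1/2},\qquad
\|U_i\|_{L^q}\ls_*\ell(mf)^{1/2},\quad\|U_i\|_{L^p}\ls_*f^{1/2}\quad(i=2,3).
\]
By \eqref{split}, $|\int F\psi|\ls_*Mg^{1/2}\ell m$, and the last two terms of \eqref{id} are $\ls_*M(fg)^{1/2}\ell m^{1/2}$.

Multiply \eqref{id} by a time cutoff $\phi$, supported in $|t-t_1|<h$ and equal to $1$ for $|t-t_1|\le3h/4$, and integrate. By \eqref{good}, the right side is
\[
\ls_*(mA_M)^{1/2}h+MV^{1/2}\ell m+M(A_MV)^{1/2}\ell m^{1/2}h+m^{1/2}H^{(1-\ga)/2}Vh .
\]
The last term accounts for the jumps of $\int F\psi$ at the cuts, through \eqref{cut} and the bound on $\|U_1\|_{L^\infty}$. We have
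\[
H^{(1-\ga)/2}V\le A_M^{1/2}\le M^{\ga-\de/2}m^{1/2},\qquad
MV^{1/2}\ell\le M^{\ga-\de}h,\qquad M(A_MV)^{1/2}\le M^{\ga-2\de}.
\]
Hence each of the four terms is at most $CM^{\ga-\de/2}mh$.

On the left side, split $P$ inside $\eta*P$ at the level $\rho=M$. The lower part contributes at most $\int FM^\ga\le(2/3)^\ga\int FP$, which is absorbed. By \eqref{P}, the upper part contributes at most $Cm\ell^{-2}M^\ga mh=CM^{\ga-\de}mh$. Thus
\begin{equation}\label{FP}
\iint\phi FP\,dx\,dt\ls M^{\ga-2\de/5}mh .
\end{equation}

Next let $y(t)=\int\varphi(\rho-2M)_+dx\le M^{1-\ga}\int FP\,dx$. By \eqref{FP}, $y\ls M^{1-2\de/5}m$ at some time in $[t_1-3h/4,t_1-h/2]$. Cuts decrease $y$, and between cuts
\[
y'=-2M\int_{\{\rho>2M\}}\varphi\div u+\int(\rho-2M)_+(u-\dot Z)\cdot\na\varphi\ls_*M(mf)^{1/2}.
\]
Since $A_M^{1/2}h\ls M^{-\de/2}m^{1/2}$, we get $y\ls M^{1-2\de/5}m$ for $|t-t_1|\le h/2$.

The parameters in $\cP(2M,\ell',R-\ell)$ satisfy $m'\gtrsim M^{-\de/10}m$ and $M^{-\de/20}h\ls h'\le h/2$. The last bound on $y$ and \eqref{FP} therefore prove the lemma for large $M$.
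\end{proof}

The mass bound makes the pressure term in \eqref{c1} a damping term.

\begin{lemma}\label{l43}
Let $t_1$ be good at level $M$ and let $\cP(M,\ell_M,R)$ hold. Let $a$ be a starting time and $a\le b\le t_1+h_M$. Let $X$ be a particle path such that, for $t\in[a,b]$,
\[
B(X(t),\ell_M)\subset D(t,R)\quad\text{and}\quad\rho\le16M\ \text{ in }B(X(t),\ell_M).
\]
If $\rho(X(a),a)\le4M$, then $\rho(X(b),b)\le5M$. If also $b-a\ge h_M/4$, then $\rho(X(b),b)\le2M$.
\end{lemma}

\begin{proof}
Use Proposition \ref{p31} with a single stage and $r_0=\ell_M/2$. By \eqref{P}, the part of $P$ where $\rho>M$ contributes $O(M^{-\de})$ to $\int\eta_{r_0}*P\,dt$. Together with \eqref{DN} and \eqref{far}, this gives
\[
\nu\log\frac{\rho(X(b),b)}{\rho(X(t'),t')}\le\int_{t'}^b\big(M^\ga-P(X)\big)dt+o(1)\qquad\text{as }M\to\infty .
\]
The integrand is at most $-M^\ga/2$ while $\rho(X)\ge3M/2$. Take $t'$ to be the last time at which $\rho(X)\le3M/2$, or $t'=a$ if there is none. We find
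\[
\rho(X(b),b)\le(1+o(1))\max\big\{3M/2,\ 4Me^{-M^\ga(b-a)/(2\nu)}\big\}.
\]
Both assertions follow.
\end{proof}

We first apply these lemmas in the global setting. Let $\theta=\kappa/(16\ga)$ and
\[
\ol g(t,h)=\sup_{h'\ge h}\frac{\g([t-h',t+h'])}{2h'} .
\]
As a function of $h$, $\ol g$ is nonincreasing and $h\ol g$ is nondecreasing, so $\ol g$ is continuous. It is bounded as $h\to0$ unless $t$ is a cut time. Also, $\cM\g\ge\ol g(t,h)$ on $[t-h,t+h]$. We call the pair $(t,h)$ \emph{calm} if $\ol g(t,h)\le h^{-\theta}$. In the next two lemmas, times lie in $[T_0/2,T+1/2]$.

\begin{lemma}\label{l44}
There is $h_*>0$ such that the following holds if $h\le h_*$ and $(t,h)$ is calm. The interval $[t-2h,t+2h]$ contains no cut, and $\rho\le h^{-1/(4\ga)}$ on $\T$ during it. For every particle path,
\begin{equation}\label{calm}
\int_{t-h}^{t+h}|\dot X|^2ds\ls h^{1-\theta}\log\frac1h,\qquad
\rho(X(t),t)\le\frac98\rho(X(t'),t')\quad\text{for }t'\in[t-h,t].
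\end{equation}
\end{lemma}

\begin{proof}
Let $\rho^*=h^{-1/(4\ga)}$. If $\rho^*\ge4H$, the density bound is trivial. There is no cut in this case, because $4h^{1-\theta}<H^{\kappa-\ga}$.

Suppose $\rho^*<4H$. Work in the global setting with
\[
M=(\rho^*)^{1/2},\qquad V=Ch^{-\theta}=CM^{\kappa/2},\qquad M_n=2^nM .
\]
Then $V_M=M^{\ga-1}$ and $A_M=M^{\ga-1-4\de}\ge V$. So every $t_1$ with $\cM\g(t_1)\le V$ is good at level $M$.

The energy bound gives $\cP(M,\ell,R)$ with $\ell=CM^{(\de-\ga)/2}$. Apply Lemma \ref{l42} repeatedly. After a number $n_0=n_0(\ga,\de)$ of steps, all of them at levels below $H/2$, the length has been reduced to $\ell_{M_n}$. Hence $\cP(M_n,\ell_{M_n},R)$ holds for all $n\ge n_0$.

We claim that, for $n\ge n_0$,
\begin{equation}\label{desc}
\rho\le2M_n\quad\text{for }t\in J_n\triangleq\big[t_1+\tfrac34h_{M_n},\,t_1+h_{M_n}\big].
\end{equation}
This is clear for large $n$, since $\rho\le4H$. Assume it for $n+1$ and choose a starting time $a\in J_{n+1}$ for the level $M_n$. Then $\rho(\cdot,a)\le4M_n$ and $a\le t_1+h_{M_n}/2$. As long as $\rho\le16M_n$, Lemma \ref{l43} gives $\rho\le5M_n$. By continuity this bound persists up to $t_1+h_{M_n}$. The second assertion of Lemma \ref{l43} then gives \eqref{desc}.

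Put $h'=h_{M_{n_0}}$, which is much larger than $h$. Since $(t,h)$ is calm, the weak type inequality provides $t_1\in[t-\frac{15}{16}h',t-\frac{13}{16}h']$ with $\cM\g(t_1)\le V$, if the constant in $V$ is large. Now \eqref{desc} gives $\rho\le2M_{n_0}\le\rho^*<4H$ on a neighborhood of $[t-2h,t+2h]$. In particular there is no cut.

To prove \eqref{calm}, choose $a\in[t-2h,t-h]$ with $g(a)\ls h^{-\theta}$. Apply Proposition \ref{p31} on $[a,t+h]$ with a single stage, density bound $\rho^*$, $r_0^2=h/\rho^*$ and $D=N=Ch^{1-\theta}\log(1/h)$. The quantities $\ep$, $\mathcal F$ and $(\rho^*)^\ga h$ all tend to $0$ with $h$.
\end{proof}

The next lemma limits the motion of particles. Write $L\Phi_r=\de_0I-\Theta_r$. The matrix $\Theta_r$ is supported in $\{r\le|y|\le2r\}$, is $O(r^{-2})$, and has integral $I$. Put $u^r=\Theta_r^{\sf T}*u$.

\begin{lemma}\label{l45}
Let $X$ be a particle path and $J$ a time interval.
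\begin{enumerate}
\item[\rm(i)] If $|J|\le h_*$ and $\cM\g\ge|J|^{-\theta}$ on $J$, then $\int_J|\dot X|\,dt\ls\int_J(\cM\g)^{5/8}dt$.
\item[\rm(ii)] If $|J|\le1$ and $r$ is small, then $\big|\int_J(\dot X-u^r(X,t))\,dt\big|\ls r^{\theta/32}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For each $t\in J$ that is not a cut time, take the largest $h\le|J|$ such that $(t,h)$ is calm. Let $J'=[t-h,t+h]$. Either $h=|J|$ or $\ol g(t,h)=h^{-\theta}$. In both cases $\cM\g\ge h^{-\theta}$ on $J'\cap J$, and this set has length at least $h$. By \eqref{calm},
\[
\int_{J'}|\dot X|\,dt\ls h^{1-\theta/2}\Big(\log\frac1h\Big)^{1/2}\ls\int_{J'\cap J}(\cM\g)^{5/8}dt .
\]
Now sum over a subcover of bounded overlap.

(ii) Cover $J$ by consecutive intervals $[t-h,t+h]$ with $h=r^{1/8}$. On a calm interval, with $\Phi_r=\Phi_r(x-X)$, the momentum equation gives
\[
\dot X-u^r(X)=-\frac d{dt}\int\Phi_r\rho u\,dx+\int\big((u-\dot X)\cdot\na\Phi_r\big)\rho u\,dx+\int P\div\Phi_r\,dx .
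\]
We have $\|\Phi_r\|_{L^2}\ls r$ and $\|\na\Phi_r\|_{L^{4/3}}\ls r^{1/2}$. By Lemma \ref{l44}, the integral of the right side over any subinterval is $O(r^{1/2}h^{-1/4})$. The calm intervals therefore contribute $O(r^{1/2}h^{-5/4})$ in total.

On the remaining intervals $\cM\g\ge h^{-\theta}$. By (i), \eqref{sob} and the weak type inequality, they contribute at most
\[
C\Big(\log\frac1r\Big)^{1/2}\int_{\{\cM\g\ge h^{-\theta}\}}(\cM\g)^{5/8}dt\ls h^{3\theta/8}\Big(\log\frac1r\Big)^{1/2}.\qedhere
\]
\end{proof}

We return to the local setting, with $t_1$ good at level $M$. Take $r$ to be a large negative power of $M$ in Lemma \ref{l45}(ii), and use \eqref{chain}. For every fixed $k$ and every interval $J\subset[t_1,t_1+h_M]$, we obtain
\begin{equation}\label{drift}
\operatorname*{osc}_J(X-Z)\le C_k(\log M)^{1/2}\int_Jf^{1/2}dt+M^{-k},
\end{equation}
as long as $X(t)\in D(t,3R_0/4)$. Since $h_MA_M^{1/2}\ls M^{-\de}\ell_M$, the right side is at most $\ell_M/8$ when $k$ is large. By continuity, both bounds hold for every particle that lies in $D(t,R_0/2)$ at some time $t\in[t_1,t_1+h_M]$.

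The following lemma takes the place of the continuity argument used for \eqref{desc}. That argument is not available in a disc, since nothing is known about the density just outside it.

\begin{lemma}\label{l46}
There is $c_0=c_0(\ga,\nu)>0$ with the following property. In the local setting, let $t_1$ be good at level $M$, let $a$ be a starting time, and let $a<b\le\min\{a+c_0M^{-\ga},t_1+h_M\}$. Suppose that $2\ell_M\le R\le R_0/2$ and $\rho(\cdot,a)\le8M$ in $D(a,R)$. Then
\[
\rho\le16M\quad\text{in }D(t,R-\ell_M)\quad\text{for }a\le t\le b .
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_M$ and define
\[
v(t)=c\,\ell\Big(M^\ga\frac f{A_M}+M^\ga\frac g{V_M}+M^\ga+(\cM\g)^{3/4}\Big).
\]
By \eqref{good} and the weak type inequality, we can fix $c>0$ so that $\int_a^bv\,dt\le\ell/2$. Let
\[
\mathcal U(t)=\ol{D\Big(t,\;R-\frac\ell2-\int_a^tv\,ds\Big)} .
\]
Suppose that $\rho\le16M$ in $\mathcal U(t)$ for $a\le t\le t^*$, where $t^*$ is not a cut time. We show that $\rho\le12M$ in $\mathcal U(t^*)$. Since $\rho$ is continuous apart from downward jumps at finitely many times, this proves the lemma.

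Let $X(t^*)\in\mathcal U(t^*)$. By \eqref{drift}, $B(X(a),\ell/4)\subset D(a,R)$. Let $h_0=M^{-k_0}$, with $k_0$ a large constant. Let $\tau$ be the largest number in $(0,h_0]$ such that $(t^*,\tau)$ is calm, and put $t'=\max\{a,t^*-\tau\}$. By \eqref{calm},
\begin{equation}\label{last}
\rho(X(t^*),t^*)\le\tfrac98\rho(X(t'),t').
\end{equation}
If $t'=a$ we are done. Assume $t'>a$.

For $t\in[a,t']$ put $J=[t,t^*]$ and $d(t)=\int_Jv\,ds$. We claim that
\begin{equation}\label{margin}
|(X-Z)(t^*)-(X-Z)(t)|\le d(t)/2 .
\end{equation}
Suppose first that $\tau\le|J|<h_0$. The maximality of $\tau$ gives $\cM\g\ge|J|^{-\theta}$ on $J$. Also $|\dot Z|\ls(g\log M)^{1/2}$ by \eqref{sob}. By Lemma \ref{l45}(i), the left side of \eqref{margin} is at most
\[
C(\log M)^{1/2}\int_J(\cM\g)^{5/8}ds\ls(\log M)^{1/2}h_0^{\theta/8}\ell^{-1}d(t).
\]
This proves \eqref{margin} once $k_0$ is large. For later use we note that
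\begin{equation}\label{fast}
d(t)\gtrsim\ell\,(t^*-t)^{1-3\theta/4}\qquad\text{if }\tau\le t^*-t<h_0 .
\end{equation}
Suppose next that $|J|\ge h_0$. Then $d(t)\gtrsim\ell h_0$, and
\[
d(t)\gtrsim\ell M^\ga A_M^{-1/2}\int_Jf^{1/2}ds=M^\de\int_Jf^{1/2}ds .
\]
So \eqref{margin} follows from \eqref{drift} with $k$ large.

By \eqref{margin}, $B(X(t),d(t)/2)\subset\mathcal U(t)$ for $t\in[a,t']$. Apply Proposition \ref{p31} on $[a,t']$ with $r_j=2^{-j-3}\ell$. Let $s_j$ be the last time in $[a,t']$ at which $d\ge2^{-j-1}\ell$, or $s_j=a$ if there is none. Then $\rho\le16M$ in $B_j$ during $I_j$. Moreover $\int_{I_j}v\,dt\le2^{-j}\ell$, which is \eqref{stage}.

Each term of the sum in \eqref{far} is bounded. If $j\ge C\log M$ and $I_j$ is nondegenerate, then $t^*-t\ls2^{-j}M^{-\ga}$ is less than $h_0$ on $I_j$. For these $j$, \eqref{fast} gives $|I_j|\ls2^{-j(1+3\theta/4)}$. Hence $\mathcal F\ls M^{-\de}\log M$. Finally, $\eta_{r(t)}*P\le(16M)^\ga$ at $X(t)$. So \eqref{c1} and \eqref{DN} yield
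\[
\rho(X(t'),t')\le8M\exp\big(16^\ga c_0/\nu+o(1)\big).
\]
For small $c_0$, this and \eqref{last} give $\rho(X(t^*),t^*)\le12M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p41}]
Work in the local setting with $V=C_*M^\ga$. Then
\[
\ell_M=C_*^{-1/2}M^{-\de}R_0,\qquad A_M=C_*^{-1}M^{\ga-2-4\de}.
\]
Fix $C_*$ large. By \eqref{meas}, \eqref{crit} and the weak type inequality, there is
\[
t_1\in\big[t_*-\tfrac{15}{16}h_M,\ t_*-\tfrac{13}{16}h_M\big]
\]
that is good at level $M$, provided $H\ge H_0(M)$.

We first verify $\cP(M,\ell_M,R_0-\ell_M)$. Let $m=M^{-\de}\ell_M^2$ and $\Pi(t)=\int_{D(t,R_0)}P\,dx$. By \eqref{crit},
\begin{equation}\label{small}
\int_I(f+M^\ga\Pi)\,dt\ls M^{\ga-2\de}m .
\end{equation}
This gives the second condition in \eqref{P}. For the first, let $\varphi$ be a cutoff moving with $Z$, equal to $1$ on $D(t,R_0-\ell_M)$ and supported in $D(t,R_0)$. Put $y=\int\varphi^k(\rho-M)_+dx$, with $k$ a large constant. Since $y\le M^{1-\ga}\Pi$, \eqref{small} gives $y\ls M^{1-2\de}m$ at some time in $I$ before $t_1-h_M$. Cuts decrease $y$. Between cuts, H\"older's inequality gives
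\[
y'\ls M\big(M^{-\ga}\Pi f\big)^{1/2}+\ell_M^{-1}y^{1-1/k}f^{1/2}.
\]
By \eqref{small}, the integral of the first term over $I$ is $O(M^{1-2\de}m)$, and $\ell_M^{-1}\int_If^{1/2}dt\ls M^{-\de}$. Choose $k$ so that $(Mm)^{-1/k}\le M^{\de/2}$. A continuity argument then shows that $y\le Mm$ for $|t-t_1|\le h_M$.

Let $M_n=2^nM$. Since $\sum_n\ell_{M_n}\le2\ell_M$, Lemma \ref{l42} gives $\cP(M_n,\ell_{M_n},R_0/2)$ for all $n\ge0$.

We now repeat the downward induction \eqref{desc} on shrinking discs. For some large $n$ we have $\rho\le2M_n$ everywhere, and we start from the radius $R_0/2$. Suppose that $\rho\le2M_{n+1}$ in $D(t,R)$ for $t\in J_{n+1}$, where $R_0/4\le R\le R_0/2$. Write $\ell=\ell_{M_n}$. Choose times
\[
a_0<a_1<\dots<a_k=t_1+h_{M_n},\qquad a_0\in J_{n+1},\qquad a_{i+1}-a_i\le c_0M_n^{-\ga},
\]
with $k\ls1$, such that $a_0,\dots,a_{k-1}$ are starting times at level $M_n$. We claim that
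\[
\rho\le5M_n\quad\text{in }D(t,R-3i\ell)\quad\text{for }a_0\le t\le a_i .
\]
This holds for $i=0$. If it holds for $i$, Lemma \ref{l46} gives $\rho\le16M_n$ in $D(t,R-(3i+1)\ell)$ up to time $a_{i+1}$. Consider a particle that lies in $D(t,R-3(i+1)\ell)$ at a time $t\le a_{i+1}$. By \eqref{drift}, the disc of radius $\ell$ around it has stayed in that region since time $a_0$. Lemma \ref{l43}, started at $a_0$, proves the claim for $i+1$. Its second assertion gives $\rho\le2M_n$ in $D(t,R-3k\ell)$ for $t\in J_n$.

The total loss of radius over all levels is $O(\ell_M)$, which is less than $R_0/4$. Hence $\rho\le2M$ in $D(t,R_0/4)$ for $t\in J_0$, and $J_0$ contains $\{|t-t_*|\le h_M/16\}$. Finally, \eqref{sob} gives $|Z(t)-Z(t_*)|\ls(|t-t_*|\log M)^{1/2}$. So $Q_M(Z(t_*),t_*)$ lies in this region.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

We first count the points at which the criterion fails.

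\begin{proposition}\label{p51}
For $M\ge M_0$, $H\ge H_0(M)$ and $t_*\in[T_0,T]$, every $H$-solution satisfies
\begin{equation}\label{bad}
\Big|\Big\{x\in\T:\ \sup_{Q_M(x,t_*)}\rho>2M\Big\}\Big|\le CM^{5\de-\ga}.
\end{equation}
\end{proposition}

\begin{proof}
Let $Z(t;x)$ solve \eqref{Z} with $Z(t_*;x)=x$, and put
\[
\phi(x,t)=\int_{B(x,R_0)}\big(|\na u|^2+M^\ga P\big)dy .
\]
The energy inequality gives $\int_I\int\phi\,dx\,dt\ls R_0^2$. Follow $Z(t;x)$ forward and backward from $t_*$ within $I$. In each direction, stop when the integral of $\phi(Z,t)$ reaches $\frac12M^{-2-5\de}$. Call the resulting interval $I_x$.

On $I_x$, the logarithm of the Jacobian of $x\mapsto Z(t;x)$ is bounded in absolute value by
\[
CR_0^{-1}\int_{I_x}\phi(Z,t)^{1/2}dt\ls R_0^{-1}\big(h_MM^{-2-5\de}\big)^{1/2}\ls1 .
\]
A change of variables gives
\[
\int_{\T}\int_{I_x}\phi(Z(t;x),t)\,dt\,dx\ls R_0^2 .
\]
If \eqref{crit} fails for $Z(\cdot\,;x)$, the inner integral is at least $\frac12M^{-2-5\de}$. Such points $x$ therefore have measure at most $CR_0^2M^{2+5\de}=CM^{5\de-\ga}$. Proposition \ref{p41} applies at all other points.
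\end{proof}

We shall use \eqref{bad} through the following observation. Suppose that the $R_0/16$-neighborhood of a set has measure at most $CM^{5\de-\ga}$. Taking a maximal $R_0/16$-separated subset, we see that
\begin{equation}\label{count}
\text{the set is covered by }CM^{2+5\de}\text{ discs of radius }R_0/16,\qquad R_0=M^{-(\ga+2)/2}.
\end{equation}
If this holds for all large $M$ and all small $\de$, the upper box dimension of the set is at most $4/(\ga+2)$.

\begin{proof}[Proof of Theorem \ref{th2}]
For large $H$ the initial data satisfy \eqref{dH}, and the $H$-solution coincides with $(\rho,u)$ until the density reaches $4H$. Given $t<T^*$, choose $H$ so large that this happens only after time $t$. Then \eqref{bad} and \eqref{count} apply to $\{\rho(\cdot,t)>2M\}$. This gives \eqref{cover} after renaming $M$ and $\de$. Bounded values of $M$ are covered by enlarging $C$.

Let $T^*<\infty$. The set $\mathcal B$ is closed, and it is nonempty by Lemma \ref{l21}. Take $t_*=T^*$. Every point within distance $R_0/16$ of $\mathcal B$ belongs to the set in \eqref{bad} for all large $H$. By Fatou's lemma, \eqref{count} applies to $\mathcal B$.
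\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Choose smooth data such that $\rho_0^H\to\rho_0$ in $L^\ga$ and $(\rho_0^H)^{1/2}u_0^H\to m_0/\sqrt{\rho_0}$ in $L^2$. We let them converge slowly enough for \eqref{dH} to hold. Let $(\rho^H,u^H)$ be the corresponding $H$-solutions. By Lemma \ref{l32}, their intervals of existence exhaust $[0,\infty)$ as $H\to\infty$. We pass to subsequences without comment, and bars denote weak limits.

\emph{Step 1: the limit equations.} By \eqref{cut}, the $H$-solutions satisfy \eqref{ns} up to source terms that are measures of total variation $O(H^{(1-\ga)/2})$. Up to vanishing errors, $\rho^H$ and $\rho^Hu^H$ are therefore equicontinuous in time with values in a negative Sobolev space. They are bounded in $L^\ga$ and $L^{2\ga/(\ga+1)}$, respectively, and both spaces embed compactly in $H^{-1}(\T)$. As in \cite{FNP}, it follows that $u^H\rightharpoonup u$ in $L^2_{\rm loc}([0,\infty);H^1)$ and that
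\[
\rho^H\to\rho,\qquad\rho^Hu^H\to\rho u,\qquad\rho^Hu^H\otimes u^H\to\rho u\otimes u
\]
in the sense of distributions.

By Lemma \ref{l44} and the weak type inequality, $\max\rho^H(\cdot,t)\le h^{-1/(4\ga)}$ for all $t\in[T_0,T]$ outside a set of measure $Ch^\theta$. Since $\int P(\rho^H)\,dx$ is bounded uniformly in time, $P(\rho^H)$ is equi-integrable on $\T\times(0,T)$. Hence it converges weakly in $L^1$ to a function $\ol P$.

\emph{Step 2: strong convergence of the density.} The measures \eqref{meas} converge weakly on $[0,T+1]$ to a measure $\g^\infty$. Almost every $t$ satisfies $\cM\g^\infty(t)<\infty$. For such $t$ and a fixed small $h$, the pair $(t,h)$ is calm for all large $H$. By Lemma \ref{l44}, the approximations are exact classical solutions near $t$, with uniformly bounded density. The weak continuity of the effective viscous flux \cite{L,FNP} therefore gives, for every $k\ge1$,
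\begin{equation}\label{evf}
\ol{P\,\mathcal T_k(\rho)}-\ol P\;\ol{\mathcal T_k(\rho)}
=\nu\Big(\ol{\mathcal T_k(\rho)\div u}-\ol{\mathcal T_k(\rho)}\div u\Big)\quad\text{a.e.\ in }\T\times(0,T).
\end{equation}

For $H\ge3k$, cuts do not change $\mathcal T_k(\rho^H)$, so this function satisfies the renormalized continuity equation exactly. The rest of this step is the argument of \cite[Section 4]{FNP}; see also \cite[Chapter 6]{F}. Identity \eqref{evf} implies
\[
\sup_k\,\limsup_{H\to\infty}\|\mathcal T_k(\rho^H)-\mathcal T_k(\rho)\|_{L^{\ga+1}(\T\times(0,T))}<\infty .
\]
Since $\ga+1>2$, the limit $(\rho,u)$ is a renormalized solution of the continuity equation, and $\rho\in C([0,\infty);L^1)$.

Let $\mathcal L_k(s)=s\int_1^s\mathcal T_k(z)z^{-2}dz$. This function is affine for $s\ge3k$. By \eqref{cut}, all cuts together change $\int\mathcal L_k(\rho^H)\,dx$ by $O(H^{1-\ga})$ for fixed $k$. The left side of \eqref{evf} is nonnegative, and so
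\[
\int\Big(\ol{\mathcal L_k(\rho)}-\mathcal L_k(\rho)\Big)(t)\,dx
\le\int_0^t\!\!\int\Big(\mathcal T_k(\rho)-\ol{\mathcal T_k(\rho)}\Big)\div u\,dx\,ds .
\]
The right side tends to $0$ as $k\to\infty$, by interpolation between $L^1$ and $L^{\ga+1}$. Hence $\ol{\rho\log\rho}=\rho\log\rho$. Thus $\rho^H\to\rho$ strongly in $L^1(\T\times(0,T))$, and $\ol P=\rho^\ga$. Inequality \eqref{en} follows by lower semicontinuity. So $(\rho,u)$ is a finite energy weak solution.

\emph{Step 3: the singular set.} If $\operatorname{ess\,sup}_{Q_M(x,t_*)}\rho>2M$, then $\sup_{Q_M(x,t_*)}\rho^H>2M$ for all large $H$ in our sequence. By Fatou's lemma, \eqref{bad} holds for $\rho$, with the essential supremum, at every $t_*\in[T_0,T]$.

Consider the set of $x$ for which the essential supremum of $\rho$ exceeds $2M$ on every neighborhood of $(x,t_*)$. Its $R_0/16$-neighborhood lies in the set in \eqref{bad}, so \eqref{count} applies to it. It contains $S_{t_*}$, which gives \eqref{dim}. Outside it, $\rho(\cdot,t_*)\le2M$ almost everywhere, because $\rho\in C([0,\infty);L^1)$. This gives \eqref{cover} and completes the proof.
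\end{proof}

\end{document}
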